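\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{add}[prop]{Addendum}

\newcommand{\co}{\colon\thinspace}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\sft}{\mathsf{t}}
\newcommand{\Tmin}{T_{\mathrm{min}}}
\newcommand{\THopf}{T_{\mathrm{Hopf}}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Dynamical convexity, entropy and systolic ratio]{A sharp systolic
inequality for dynamically convex Reeb flows of zero entropy}
\author{Claude}
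\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a dynamically convex contact form on the $3$-sphere has
systolic ratio smaller than~$2$ if its Reeb flow has zero topological
entropy, for instance if it is Bott integrable. The constant is optimal.
This answers, in zero entropy, a question of Abbondandolo, Bramham,
Hryniewicz and Salom\~ao. Another of their questions is answered in the
negative by an integrable example. The proof evaluates the contact volume
as a mean winding number, using the structure theory of Franks and Handel.
\end{abstract}

\maketitle

\section{Introduction}
For a contact form $\alpha$ on a closed $3$-manifold, write
$\Tmin(\alpha)$ for the shortest period of a closed Reeb orbit, and
$\vol(\alpha)$ for the integral of $\alpha\wedge\rmd\alpha$. A
\emph{systolic inequality} is an upper bound, on some class of contact
forms, for the \emph{systolic ratio}
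\[ \rho(\alpha):=\frac{\Tmin(\alpha)^2}{\vol(\alpha)}.\]
Abbondandolo, Bramham, Hryniewicz and Salom\~ao (ABHS) showed that fixing
the contact structure does not lead to such a bound \cite{abhs18,abhs19}.
According to Geiges, Hedicke and Sa\u{g}lam~\cite{ghs26}, this remains so
if $\alpha$ is required to be \emph{Bott integrable}, that is, to have a
Reeb-invariant Morse--Bott function~\cite{ghs24}.

On the $3$-sphere the natural additional hypothesis is convexity. The
systolic ratio of convex hypersurfaces in $\R^4$ is bounded~\cite{vite00},
although not by~$1$, as Viterbo had conjectured~\cite{haos}. Convexity is
not a symplectically invariant notion, and its usual invariant substitute
is the following. For a closed Reeb orbit~$\gamma$, possibly multiply
covered, let $T(\gamma)$ be its period and $\rot(\gamma)$ the rotation
number of the linearised flow along~$\gamma$, relative to a global
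trivialisation of $\ker\alpha$. All angles in this paper are measured in
full turns. A tight contact form on $S^3$ is \emph{dynamically
convex}~\cite{hwz98} if $\rot(\gamma)>1$ for all~$\gamma$; equivalently,
all Conley--Zehnder indices are at least~$3$.

In \cite{abhs18b}, ABHS found dynamically convex forms with systolic ratio
arbitrarily close to~$2$. In Section~1.2 of that paper they asked whether
$\rho(\alpha)<2$ for every dynamically convex~$\alpha$. Even the existence
of a finite bound is an open problem, cf.~\cite{hloqs}. The bounds in the
literature require actual convexity, closeness to a Zoll form
\cite{abhs18,abbe23}, or a symmetry; see \cite{ghr22} for toric domains and
\cite{vial,mrv} for circle actions. Our main result answers the question
of ABHS for all flows without chaos. No symmetry or non-degeneracy is
assumed.

\begin{thm}
\label{thm:main}
Let $\alpha$ be a dynamically convex contact form on $S^3$ whose Reeb flow
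has zero topological entropy. Then
\[ \rho(\alpha)<2.\]
In particular, this holds for all dynamically convex, Bott-integrable
contact forms. Already on this smaller class the supremum of $\rho$
equals~$2$.
\end{thm}

Thus, on the tight $3$-sphere the large systolic ratios of \cite{ghs26}
cannot be achieved without orbits of index at most~$2$.

A \emph{Hopf orbit} is a simple, unknotted closed Reeb orbit of
self-linking number~$-1$. Dynamically convex forms have Hopf
orbits~\cite{hwz98}, and we write $\THopf(\alpha)$ for the infimum of
their periods.

\begin{add}
\label{add:hopf}
Under the assumptions of Theorem~\ref{thm:main} we have
$\THopf(\alpha)^2\leq 2\vol(\alpha)$.
\end{add}

If $\alpha$ is induced on the boundary of a star-shaped domain
$X\subset\R^4$, then $\THopf(\alpha)$ is the cylindrical capacity of~$X$,
by a theorem of Edtmair~\cite{edtm24}. In the situation of the addendum,
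therefore, every normalised symplectic capacity satisfies
$c(X)^2\leq 4\,\mathrm{Vol}(X)$, which is Viterbo's inequality up to a
factor~$2$.

The next proposition shows that both the bound on $\rho$ and the bound on
$\rot$ in Theorem~\ref{thm:main} are sharp. As in \cite{abhs18b}, let
$s(\alpha)$ and $S(\alpha)$ be the infimum and the supremum of
$\Tmin(\alpha)\rot(\gamma)/T(\gamma)$ over all closed orbits.
Question~(iii) in Section~1.2 of that paper asks whether
$\rho(\alpha)\geq n$ implies $s\leq 2-(n-1)^2$ and $S-s\geq(n-1)^2$. By
part (c) below, neither inequality need hold.

\begin{prop}
\label{prop:examples}
For every $\varepsilon>0$, each of the following is realised by a
Bott-integrable tight contact form $\alpha$ on~$S^3$:
\begin{enumerate}[(a)]
\item $\alpha$ is dynamically convex and $\rho(\alpha)>2-\varepsilon$.
\item All closed orbits have $\rot>1-\varepsilon$, and $\rho(\alpha)>2$.
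\item $\rho(\alpha)>3$ and $-8/5\leq s(\alpha)\leq S(\alpha)\leq 5/3$.
\end{enumerate}
\end{prop}

Here is an outline of the proof of Theorem~\ref{thm:main}. In
Section~\ref{section:winding} we write the volume as the mean winding
number of pairs of points under the return map of a disc-like global
surface of section. In zero entropy, results of Franks--Handel
\cite{frha12} and Le Calvez--Tal \cite{leta22} allow us to cut the disc
into invariant continua, called layers, which take the place of the
Liouville tori of an integrable flow (Section~\ref{section:layers}). These
may be wild and of positive area. In Section~\ref{section:inside} we show
that they nevertheless contribute to the volume as invariant tori would,
except for periodic islands inside layers of rational rotation number. Such
islands are where the plugs of \cite{abhs18,abhs19,ghs26} remove volume. In
Section~\ref{section:positivity} we use dynamical convexity, for orbits of
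all periods, to bound the loss of volume in an island.
Section~\ref{section:examples} contains the examples, and in
Section~\ref{section:proof} we add up the contributions of the layers.

The entropy assumption enters only through Theorem~\ref{thm:fh} below, but
it does so in an essential way. For flows of positive entropy we obtain no
bound, and the question of ABHS remains open.

\section{Volume and winding numbers}
\label{section:winding}
Except in Section~\ref{section:examples}, the form $\alpha$ is as in
Theorem~\ref{thm:main}, and $\gamma_0$ is a Hopf orbit of period~$a$. By
\cite[Theorem~1.7]{hryn14} this orbit bounds a disc-like global surface of
section~$D$. We may take $D$ to be $\partial$-strong; see \cite{flhr} and
\cite[Section~2.2]{edtm24}. This means that on the solid torus obtained by
blowing up $S^3$ along~$\gamma_0$, the disc $D$ is a global cross-section
of the extended Reeb flow, boundary included.

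Identify $D$ with the closed unit disc in~$\C$, oriented by $\rmd\alpha$.
Identify the solid torus with $D\times\R/\Z$ in such a way that the flow is
positively transverse to all discs $D\times\{t\}$, and the circles
$\{x\}\times\R/\Z$ in the boundary torus are homotopic there to meridians
of~$\gamma_0$. The flow lines then describe an isotopy $\varphi_t$ of~$D$,
where $\varphi:=\varphi_1$ is the return map and
$\varphi_{t+1}=\varphi_t\circ\varphi$. Let $\tau\co D\rightarrow\R^+$ be
the return time, $\lambda:=\alpha|_D$, and $\mu$ the $\varphi$-invariant
measure defined by~$\rmd\lambda$, which we call area. Then
\[ \mu(D)=a,\qquad\varphi^*\lambda-\lambda=\rmd\tau,\qquad
\vol(\alpha)=\int_D\tau\,\rmd\mu.\]
By Abramov's formula and the variational principle, and because circle
diffeomorphisms have zero entropy, $\varphi$ has zero topological entropy.

On the boundary torus, $\alpha$ is closed and has period zero on the
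meridian. So for $x\in\partial D$ the number $\tau(x)$ is the integral of
$\lambda$ along the path $\varphi_t(x)$, $t\in[0,1]$. The time average of
$\tau$ along $\partial D$ therefore equals $a$ times the rotation number of
$\varphi_t|_{\partial D}$. In particular, this rotation number is positive.

For $x\neq y$ in $D$, let $w_n(x,y)$ be the total change in the argument of
$\varphi_t(x)-\varphi_t(y)$ for $t\in[0,n]$. There is a constant $K$ with
$|w_1|\leq K$, since the vector field generating $\varphi_t$ is Lipschitz.
The \emph{winding number}
\[ \ell(x,y):=\lim_{n\rightarrow\infty}\frac{w_n(x,y)}{n}\]
is symmetric in $x$ and~$y$. By the ergodic theorem it exists
$(\nu\times\mu)$-almost everywhere, for any finite measure $\nu$ invariant
under an iterate of~$\varphi$. For $y\in\partial D$ it equals the rotation
number of $\varphi_t|_{\partial D}$.

Write $\angle(c,y)$ for the total change in the argument of $c-y$ along a
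path $c$ that avoids~$y$. If $c$ runs from $x$ to~$x'$, the homotopy
$\varphi_t(c)-\varphi_t(y)$ shows that
\begin{equation}
\label{eqn:arc}
w_n(x',y)-w_n(x,y)=\angle\bigl(\varphi^n(c),\varphi^n(y)\bigr)-\angle(c,y).
\end{equation}

The following formula goes back to Fathi; see \cite{gagh97,bech}.

\begin{lem}
\label{lem:action}
For every finite $\varphi$-invariant measure $\nu$ on $D$ we have
\[ \int_D\tau\,\rmd\nu=\iint_{D\times D}\ell\,\rmd\nu\,\rmd\mu.\]
\end{lem}

\begin{proof}
Let $\vartheta_y$ be the angular form centred at~$y$. The continuous
$1$-form $\lambda_0:=\int\vartheta_y\,\rmd\mu(y)$ is a primitive of
$\rmd\lambda$, so $\lambda_0=\lambda+\rmd u$. Put
$W(x):=\int w_1(x,y)\,\rmd\mu(y)$. From
$\rmd_xw_1=\varphi^*\vartheta_{\varphi(y)}-\vartheta_y$ we get
$\rmd W=\varphi^*\lambda_0-\lambda_0$. Hence $W$ and
$\tau+u\circ\varphi-u$ differ by a constant, which is zero because $W$ and
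$\tau$ have the same time average along~$\partial D$. Now integrate and
apply the ergodic theorem.
\end{proof}

For $m\in\N$ we set
\[ \ell_m:=m\ell+m-1.\]
This is the winding number of the map $\varphi^m$ for the isotopy that
consists of $\varphi_t$, $t\in[0,m]$, followed by $m-1$ full rigid
rotations. Notice that
\begin{equation}
\label{eqn:iterate}
\ell_{mq}=q\ell_m+q-1.
\end{equation}
By $\Fix(\varphi^m)$ we mean the set of \emph{interior} fixed points
of~$\varphi^m$. On pairs of distinct such points, $\ell_m$ is an integer.
For $z\in\Fix(\varphi^m)$ we define $\ell(z,z)$ as the mean rotation, per
unit time, of tangent vectors at $z$ under the differential
of~$\varphi_t$. Along a circle $\{x\}\times\R/\Z$ near the boundary, the
constant framing of the discs makes one positive turn relative to a global
trivialisation of the normal bundle of the Reeb flow, as one sees by
looking at the vector pointing towards~$\gamma_0$. So the closed orbit
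$\gamma$ made up of $m$ returns of $z$ has $\rot(\gamma)=m\ell(z,z)+m$. We
conclude that
\begin{equation}
\label{eqn:convex}
\ell_m(z,z)=\rot(\gamma)-1>0\quad\text{and}\quad
\ell_m(z,y)>0\ \text{ for }y\in\partial D.
\end{equation}

\section{Cutting the disc into layers}
\label{section:layers}
Fix $m\in\N$ and put $f:=\varphi^m$. For $z\in\Fix(f)$ we write
$r_z:=\ell_m(z,\,.\,)$. This $f$-invariant function is the rotation number
of $f$ on the closed annulus obtained by blowing up $D$ at~$z$.

\begin{thm}[Franks--Handel, Le Calvez--Tal]
\label{thm:fh}
Since $f$ preserves area and has zero entropy, the following statements
hold.
\begin{enumerate}[(i)]
\item For every $z\in\Fix(f)$, the function $r_z\co D\rightarrow\R$ is
defined everywhere and continuous.
\item There is a countable family $\calA(f)$ of pairwise disjoint,
$f$-invariant open annuli in $\Int(D)\setminus\Fix(f)$, permuted
by~$\varphi$, whose union contains all recurrent points of
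$\Int(D)\setminus\Fix(f)$.
\end{enumerate}
\end{thm}

Part (i) is \cite[Theorem~1.5]{frha12}; for rotation numbers in $\R$ rather
than $\R/\Z$ see \cite[Theorem~A]{leta22}. Part (ii) is
\cite[Theorem~1.2 and Remark~1.3]{frha12}, applied to the sphere
$D/\partial D$. That theorem excludes maps of finite order and maps with
only two periodic points on the sphere. In those cases $f$ is the identity
or $\Fix(f)$ is a single point, and (ii) is trivial.

By a \emph{cell} we mean a connected and simply connected open subset of
$\Int(D)$. The frontier of a cell is connected. By Poincar\'e recurrence
and Brouwer's translation theorem, a cell invariant under $\varphi^k$
contains a fixed point of~$\varphi^k$. For a connected open set
$O\subset\Int(D)$, let $\wh{O}$ be the smallest cell containing it, that
is, the union of the discs bounded by Jordan curves in~$O$. For an annulus
$U$, the set $\wh{U}\setminus U$ is compact. If $U,U'$ are disjoint annuli
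and $\wh{U}$ meets $\wh{U}'$, then $\wh{U}\subset\wh{U}'\setminus U'$ or
vice versa.

\begin{lem}
\label{lem:cell}
Let $\Delta$ be a cell with $f^j(\Delta)=\Delta$, and let
$z'\in\Delta\cap\Fix(f^j)$.
\begin{enumerate}[(i)]
\item If $x\in\Delta$ is recurrent, $y\notin\Delta$, and $\ell(x,y)$
exists, then $\ell(x,y)=\ell(z',y)$.
\item If $z\in\Fix(f)\setminus\Delta$, then $r_z$ is constant on~$\Delta$,
with value in~$\frac{1}{j}\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Join $z'$ to $x$ by a path $c$ in~$\Delta$. When $f^{jn}(x)$ is close
to~$x$, the path $f^{jn}(c)$ is homotopic in $\Delta$ to $c$ followed by a
short segment. Since $f^{jn}(y)\notin\Delta$, the right-hand side of
\eqref{eqn:arc} is bounded along these return times. This proves~(i). For
(ii), take $y=z$ and use the density of recurrent points.
\end{proof}

We shall need Atkinson's theorem \cite{atki76} in the following form. If a
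continuous function on a compact metric space has mean zero for an ergodic
measure of a homeomorphism, then almost every point returns arbitrarily
close to itself along a sequence of times at which the Birkhoff sums tend
to zero. The next lemma is a standard consequence,
cf.~\cite[Section~2]{frha12}.

\begin{lem}
\label{lem:integer}
Let $z\in\Fix(f)$, $k\in\Z$, and let $U\subset\Int(D)\setminus\{z\}$ be an
$f$-invariant open annulus with $z\in\wh{U}$. If $U\cap\{r_z=k\}$ has
positive mass for some finite $f$-invariant measure, then it contains a
fixed point of~$f$.
\end{lem}

\begin{proof}
We may assume the measure to be ergodic. Lift $f$ to the universal cover
$\wt{U}\cong\R^2$ so that the mean angular displacement about $z$ is zero.
By Atkinson's theorem this lift has a recurrent point, and by Brouwer's
theorem it has a fixed point.
\end{proof}

A \emph{layer} of $z\in\Fix(f)$ is a connected component $L$ of a level set
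of~$r_z$. Let $L^-$ be the component of $D\setminus L$ containing~$z$, and
$L^+$ the one containing~$\partial D$; these sets are empty if $z\in L$ or
$\partial D\subset L$, respectively. Put
\[ a_-(L):=\mu(L^-),\qquad a_+(L):=\mu(L^-)+\mu(L).\]
We also regard $a_{\pm}$ as functions on $D$, constant on layers. The first
part of the next lemma is a variant of \cite[Theorem~1.4]{frha12}.

\begin{lem}
\label{lem:layers}
Every layer $L$ of $z$ is $f$-invariant, $D$ is the disjoint union of
$L^-$, $L$ and~$L^+$, and $L^-$ is a cell or empty. The layers are totally
ordered by setting $L'<L$ if $L'\subset L^-$. The function $a_-$ is lower
and $a_+$ is upper semicontinuous. The intervals $[a_-(L),a_+(L)]$ form a
partition of $[0,a]$, and the function
\[ \sigma\co[0,a]\longrightarrow\R,\qquad
\sigma|_{[a_-(L),a_+(L)]}:=r_z(L),\]
is continuous.
\end{lem}

\begin{proof}
Every component of an invariant open set is periodic, since it has positive
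area. Let $O_{\varepsilon}$ be the component of
$\{|r_z-r_z(L)|<\varepsilon\}$ containing~$L$. The closures of these sets
shrink to $L$ as $\varepsilon\rightarrow 0$. If $z$ could be joined to
$\partial D$ in $D\setminus L$, then for small $\varepsilon$ the set
$\wh{O}_{\varepsilon}$ would be a periodic cell not containing~$z$. By
Lemma~\ref{lem:cell}\,(ii), $L=O_{\varepsilon}$ would be both open and
closed, which is absurd. So $L^-\cap L^+=\emptyset$.

A component of $D\setminus L$ other than $L^+$ is a bounded complementary
domain of a plane continuum, and hence a cell. Suppose such a component
does not contain~$z$. It is not contained in the level set of~$L$, so it
contains a component $O$ of $\{r_z\neq r_z(L)\}$, and with it the periodic
cell~$\wh{O}$. Then $r_z$ is constant on~$O$, contradicting continuity at
the frontier of~$O$. Thus $D=L^-\sqcup L\sqcup L^+$.

A layer $L_1\neq L$ lies in $L^-$ or in~$L^+$. In the first case the
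continuum $L\cup L^+$ lies in~$L_1^+$; in the second, $L^-\cup L$ lies
in~$L_1^-$. This gives the total order. For $L_1<L$, the open set
$L_1^+\cap L^-$ is non-empty because $D$ is connected. Hence there are
layers between $L_1$ and~$L$, and $a_+(L_1)<a_-(L)$. As $f$ permutes the
layers and preserves~$a_-$, each layer is invariant.

The set $L^-$ is the increasing union of the open sets $L_1^-$ with
$L_1<L$, and $a_-\geq\mu(L_1^-)$ on the neighbourhood $L_1^+$ of~$L$. So
$a_-$ is lower semicontinuous, and the argument for $a_+$ is symmetric. For
$s\in[0,a]$, the open sets $\{a_+<s\}$ and $\{a_->s\}$ are disjoint proper
subsets of~$D$, so they do not cover~$D$. Hence $s$ lies in the interval of
some layer $L(s)$. If $s_n\rightarrow s$, then by semicontinuity the layers
$L(s_n)$ accumulate only on $L(s)$. This shows that $\sigma$ is continuous.
\end{proof}

We put
\[ b(s):=\int_s^a\sigma,\qquad\text{so that}\qquad
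\int_{L^+}r_z\,\rmd\mu=b\bigl(a_+(L)\bigr).\]
Lemma~\ref{lem:cell}\,(i), applied to the cell~$L^-$, gives
\begin{equation}
\label{eqn:outer}
\ell_m(x,y)=r_z(L)\quad\text{for recurrent $x\in L^-$ and $y\in L$,}
\end{equation}
whenever the left-hand side exists. In words, two points in different
layers wind about each other at the rate of the outer layer.

A single fixed point does not detect all of the dynamics. So for each
$U\in\calA(f)$ we choose a point $z_U\in\wh{U}\cap\Fix(f)$. A layer of
$z_U$ that meets~$U$, and on which $r_{z_U}$ is not an integer, will be
called a \emph{ring} of~$f$ (belonging to~$U$). By Theorem~\ref{thm:fh} and
Lemma~\ref{lem:integer}, almost every $x\notin\Fix(f)$ lies in an annulus
$U(x)\in\calA(f)$ and in a ring $L(x)$ belonging to $U(x)$.

\begin{lem}
\label{lem:rings}
A ring $L$ belonging to $U$ satisfies $L^-\subset\wh{U}$ and
$\mu(L\setminus U)=0$.
\end{lem}

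\begin{proof}
Write $z=z_U$, and consider any $V\in\calA(f)$ with $z\in\wh{V}$. The
frontier $\partial\wh{V}$ is an invariant continuum disjoint from all
annuli of $\calA(f)$. Thus every orbit closure in $\partial\wh{V}$ meets
$\Fix(f)\cup\partial D$. It follows that $r_z$ takes only countably many
values on $\partial\wh{V}$, and so is constant there. The constant is an
integer if $\partial\wh{V}\subset\Int(D)$.

In particular, $\partial\wh{U}$ lies in a single layer. If $L^-$ were not
contained in~$\wh{U}$, it would meet and hence contain $\partial\wh{U}$.
Being a cell, it would then contain~$\wh{U}$. This is impossible, since $L$
meets~$U$.

The ring $L$ contains no point of $\Fix(f)$ other than possibly~$z$, so
almost every point of $L$ lies in some $U'\in\calA(f)$. By
Lemma~\ref{lem:cell}\,(ii) we have $z\in\wh{U}'$. If $U'\neq U$, the
frontier of the smaller of the cells $\wh{U},\wh{U}'$ lies in $\Int(D)$ and
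separates $U$ from~$U'$. Then $L$ meets this frontier, where $r_z$ is an
integer, a contradiction.
\end{proof}

Consequently, distinct rings intersect in a set of area zero, and
$L(y)=L(x)$ for almost every pair $(x,y)$ with $y\in L(x)$.

\section{Winding inside a layer}
\label{section:inside}
We keep $f=\varphi^m$ and consider a layer $L$ of some $z\in\Fix(f)$.

\begin{prop}
\label{prop:rational}
Let $r_z(L)=p/q$ in lowest terms, with $q\geq 2$. Then there is a
countable, possibly empty family of disjoint cells $I\subset L$, called
\emph{islands}, with the following properties:
\begin{enumerate}[(i)]
\item $f$ permutes the islands in cycles of length~$q$.
\item $\ell_m(z',y)=p/q$ for all $z'\in I\cap\Fix(f^q)$ and
$y\in L\setminus I$.
\item $\ell_m=p/q$ almost everywhere on
$(L\times L)\setminus\bigcup_I(I\times I)$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the cells $\wh{U}$, $U\in\calA(f^q)$, that meet $L$ and do not
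contain~$z$. They lie in $L$ by Lemma~\ref{lem:cell}\,(ii). We define the
islands to be the components of their union. Any two of these cells are
nested or disjoint, so each island is an $f^q$-invariant cell. The map $f$
permutes the islands, and $f^j(I)=I$ implies $jp/q\in\Z$, again by
Lemma~\ref{lem:cell}\,(ii). This proves~(i).

Let $L_0$ be the compact invariant set $L\setminus\bigcup I$. An annulus
$U\in\calA(f^q)$ meeting $L_0$ has $z\in\wh{U}$, and
$\ell_{mq}(z,\,.\,)=p+q-1$ is an integer on~$L$. By
Lemma~\ref{lem:integer}, applied to~$f^q$, every finite $f^q$-invariant
measure on $L_0$ is therefore carried by $\Fix(f^q)\cup\partial D$. In
particular, almost every point of $L_0$ is fixed by~$f^q$, and the closure
of every $f^q$-orbit in $L_0$ meets $\Fix(f^q)\cup\partial D$.

Now let $z'\neq z$ be a point of $L\cap\Fix(f^q)$. Let $I$ be the island
containing it, or $I=\emptyset$ if there is none. The set
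$Y:=(L^-\cup L)\setminus I$ contains~$z$, and it is connected because
$L^-\cup L$ and $\partial I$ are. The continuous, $f^q$-invariant function
$\ell_m(z',\,.\,)$ is constant on $L^-$ and on each island other than~$I$,
by Lemma~\ref{lem:cell}\,(ii) for~$f^q$. It takes countably many values on
$\Fix(f^q)\cup\partial D$, and hence on~$L_0$. So it is constant on~$Y$,
with value $\ell_m(z',z)=p/q$. This proves~(ii). It also proves (iii) for
pairs with first point in~$L_0$, and Lemma~\ref{lem:cell}\,(i) takes care
of pairs with first point in an island.
\end{proof}

An irrational layer may have positive area, too. For an irrational
pseudo-rotation it is the whole disc, and in that case results like the
next one are known \cite{hutc16,leca,blp}. The idea of exploiting the small
flux of a rational approximation is borrowed from Bramham~\cite{bram15} and
Le Calvez~\cite{leca}.

\begin{prop}
\label{prop:irrational}
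If $r:=r_z(L)$ is irrational, then
$\iint_{E\times E}\ell_m\,\rmd\mu\,\rmd\mu=r\mu(E)^2$ for every
$f$-invariant Borel set $E\subset L$.
\end{prop}

\begin{lem}
\label{lem:spiral}
Let $c$ be a smoothly embedded arc in $\C\setminus\{v\}$. Then the
oscillation of $\arg(c-v)$ exceeds that of $\arg\dot{c}$ by at most~$1/2$.
\end{lem}

\begin{proof}
The arc $\beta:=\log(c-v)$ is embedded. After passing to a subarc, and
perhaps reversing it, we may assume that $\mathrm{Im}\,\beta$ is minimal at
the initial point and maximal at the end point. Then all secants from the
initial point, and all secants to the end point, point into the closed
upper half-plane. By Hopf's secant homotopy, $\dot{\beta}$ turns by at most
$1/2$ in total. The claim follows from $\dot{c}=(c-v)\dot{\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irrational}]
We work on the closed annulus $\bbA$ obtained by blowing up~$z$, and denote
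subsets of $D$ and their preimages in $\bbA$ by the same letters. The
function
\[ W_E(x):=\int_E\bigl(w_m(x,y)+m-1\bigr)\,\rmd\mu(y)\]
is continuous on~$\bbA$, and its integral against an $f$-invariant
probability measure $\nu$ equals
$\iint_{D\times E}\ell_m\,\rmd\nu\,\rmd\mu$. There is such a measure on $L$
for which this integral is $r\mu(E)$. If $z\in L$, take one on the circle
replacing~$z$. Otherwise take a limit of the normalised area measures on
$L_1^+\cap L^-$ as the layer $L_1<L$ approaches~$L$, and
use~\eqref{eqn:outer}. So it suffices to show that
$\int W_E\,\rmd\nu=\int W_E\,\rmd\nu'$ for any two $f$-invariant
probability measures $\nu,\nu'$ on~$L$.

\smallskip
\emph{Step 1: a quotient in which $E$ has small area.}
Let $\wt{\bbA}$ be the universal cover, $\theta$ its angular coordinate,
$\sft$ the deck translation, and $\wt{f}$ the lift of $f$ with rotation
numbers~$r_z$. Preimages in $\wt{\bbA}$ carry a tilde. The angle through
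which the differential of $\wt{f}$ turns tangent directions, measured in
the product framing, has a continuous real determination. It is bounded by
a constant $K_1$ depending only on $f$ and~$z$.

By a \emph{band} we mean a set $O=L_1^+\cap L_2^-$ with layers $L_1<L<L_2$,
where $L_1^+$ is omitted if $z\in L$, and $L_2^-$ is omitted if
$\partial D\subset L$. A band is an invariant essential annulus, open
in~$\bbA$. By Lemma~\ref{lem:layers} there are bands of arbitrarily small
\emph{width}~$\varepsilon$, meaning that $|r_z-r|\leq\varepsilon$ on the
closure~$\overline{O}$. All invariant probability measures on this compact
set have rotation number within $\varepsilon$ of~$r$, so over
$\overline{O}$ we have
\begin{equation}
\label{eqn:drift}
|\theta\circ\wt{f}^n-\theta-nr|\leq 2\varepsilon|n|+C
\quad\text{for all }n\in\Z.
\end{equation}
Here and below, $C$ stands for various constants independent of~$n$.

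Choose $p\in\Z$ and $q\in\N$ with $\eta:=qr-p>0$, and put
$g:=\sft^{-p}\wt{f}^q$. Fix a band $O$ of width $\eta/4q$. By
\eqref{eqn:drift} we have $\theta\circ g^j-\theta\geq j\eta/2-C$ on
$\wt{O}$ for all $j\geq 0$. Hence $g$ acts freely and properly on the
simply connected surface~$\wt{O}$, and the quotient is an annulus, possibly
with boundary. Embed this annulus in~$\C$, preserving orientation, and
write $\pi\co\wt{O}\rightarrow\C$ for the projection. The area $\mu$
descends to the quotient. If $\chi$ is the indicator function of
$\{\theta\geq 0\}$, then $\chi\circ g-\chi$ has sum $1$ along each
$g$-orbit in~$\wt{O}$. Therefore
\begin{equation}
\label{eqn:flux}
\mu\bigl(\pi(\wt{E})\bigr)=\int_{\wt{E}}(\chi\circ g-\chi)\,\rmd\mu
=\int_E(\theta\circ g-\theta)\,\rmd\mu=\eta\,\mu(E).
\end{equation}

Pull back a constant direction field on $\C$ by~$\pi$, and let
$\zeta\co\wt{O}\rightarrow\R$ be its angle in the product framing. This
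direction field is $g$-invariant, so $\zeta\circ g-\zeta$ differs from the
turning angle of $g$ by a constant integer. In particular,
$|\zeta\circ g-\zeta|\leq K_2$ for some~$K_2$. If $O'$ is a band with
closure in~$O$, then $g$ acts cocompactly over this closure, and it follows
that
\begin{equation}
\label{eqn:zeta}
|\zeta|\leq\frac{2K_2}{\eta}\,|\theta|+C\quad\text{on }\wt{O}'.
\end{equation}
We fix such a band~$O'$, of width $\varepsilon'$ so small that
$16K_2\varepsilon'\leq\eta$.

\smallskip
\emph{Step 2: comparing two orbits.}
All points of $L$ have the same rotation number. We apply Atkinson's
theorem to the difference of the two angular displacements, on the ergodic
components of $\nu\times\nu'$. For almost every pair $(x,x')$, with lifts
$\wt{x},\wt{x}'$, this yields a sequence of times $n\rightarrow\infty$ and
integers $k_n$ such that the maps $h_n:=\sft^{-k_n}\wt{f}^n$ satisfy
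$h_n(\wt{x})\rightarrow\wt{x}$ and $h_n(\wt{x}')\rightarrow\wt{x}'$. We may
also assume that the time averages $\Lambda(x),\Lambda(x')$ of $W_E$ exist.
We claim that
\begin{equation}
\label{eqn:claim}
|\Lambda(x')-\Lambda(x)|\leq(2K_1+1)\,\eta\,\mu(E).
\end{equation}
Since $r$ is irrational, $\eta$ can be taken arbitrarily small, so this
will complete the proof.

If $\pi(\wt{x})=\pi(\wt{x}')$, the points $x,x'$ lie on the same orbit and
there is nothing to prove. Otherwise join these two images by an embedded
arc in $\pi(\wt{O}')$, and lift it to an arc $c$ starting at~$\wt{x}$.
After replacing $\wt{x}'$ by an iterate under~$g$, we may assume that $c$
ends at~$\wt{x}'$. Put $c_n:=h_n(c)$. Since $h_n$ commutes with~$g$, the
arc $\pi(c_n)$ is embedded.

In the product framing, the direction of $c_n$ oscillates by at most
$2K_1n+C$. By \eqref{eqn:drift} we have $|\theta|\leq 4\varepsilon'n+C$
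along~$c_n$, so by \eqref{eqn:zeta} the function $\zeta$ oscillates by at
most $n+C$ along~$c_n$. Hence the direction of $\pi(c_n)$ in $\C$
oscillates by at most $(2K_1+1)n+C$, and Lemma~\ref{lem:spiral} gives
\begin{equation}
\label{eqn:spiral}
|\angle(\pi(c_n),v)|\leq(2K_1+1)n+C\quad\text{for all }v\notin\pi(c_n).
\end{equation}

Form a loop $\Gamma_n$ from $c_n$, the reverse of~$c$, and two short
segments. It bounds a singular disc in~$\wt{O}$. The winding numbers of its
projections to $D$ and to $\C$ are obtained by summing the local degrees of
this disc over the respective fibres. Writing $\Gamma_n^D$ for the
projection to~$D$, we thus have
\[ \int_E\angle(\Gamma_n^D,y)\,\rmd\mu(y)=
\int_{\pi(\wt{E})}\angle\bigl(\pi(\Gamma_n),v\bigr)\,\rmd\mu(v).\]
Both measures have bounded density and compact support, so the short
segments and $c$ contribute bounded amounts. By \eqref{eqn:arc} and the
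invariance of~$E$, the left-hand side equals
$n(\Lambda(x')-\Lambda(x))+o(n)$. By \eqref{eqn:flux} and
\eqref{eqn:spiral}, the right-hand side is at most
$(2K_1+1)\eta\mu(E)n+C$ in absolute value. This proves~\eqref{eqn:claim}.
\end{proof}

\section{Consequences of dynamical convexity}
\label{section:positivity}
We first promote the infinitesimal condition \eqref{eqn:convex} to a global
one. For $m=1$ the next lemma reflects the fact that fixed points bound
global surfaces of section \cite[Theorem~1.8]{hryn14}. The proof uses
unlinked sets of fixed points, a familiar tool in surface dynamics.

\begin{lem}
\label{lem:positive}
For $f=\varphi^m$ and $z\in\Fix(f)$, the function $r_z$ is positive on~$D$.
\end{lem}

\begin{proof}
Otherwise, by \eqref{eqn:convex}, its zero set is a non-empty compact
invariant subset of $\Int(D)\setminus\{z\}$. Lemma~\ref{lem:integer} then
gives $z_2\in\Fix(f)$ with $r_z(z_2)=0$. Put $z_1:=z$.

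Consider the isotopy from the identity to $f$ that defines~$\ell_m$. If it
fixes a finite set $Z$ pointwise, and the trajectory of a further fixed
point is contractible in $\Int(D)\setminus Z$, then by isotopy extension it
can be deformed, relative to its ends, so as to fix that point as well.
This does not affect winding numbers. We may therefore assume that it fixes
$z_1$ and~$z_2$.

Suppose it fixes $z_1,\ldots,z_k$, where $k\geq 2$. Blowing up these points
gives an isotopy of a compact surface $\Sigma$ with Euler characteristic
$1-k\neq 0$. The fixed points with contractible trajectory form a Nielsen
class, whose index is $1-k$ by homotopy invariance~\cite{jian83}. So this
class is not empty. It contains no point of $\partial\Sigma$, since all
boundary rotation numbers are positive by~\eqref{eqn:convex}. Hence we can
add a point~$z_{k+1}$.

We obtain an infinite sequence in $\Fix(f)$ with $\ell_m(z_i,z_j)=0$ for
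$i\neq j$. Let $z_{\infty}$ be an accumulation point. By continuity,
$r_{z_i}(z_{\infty})=0$ for all~$i$. Thus $z_{\infty}$ is an interior fixed
point, and continuity of $r_{z_{\infty}}$ gives
$\ell_m(z_{\infty},z_{\infty})=0$. This contradicts~\eqref{eqn:convex}.
\end{proof}

For pairs of points that are not fixed by~$\varphi^m$, the function
$\ell_m$ can be negative. On average, however, it is not. For a
$\varphi^m$-invariant Borel set $E\subset D$ put
\[ N_m(E):=\frac{1}{m}\iint_{E\times E}\ell_m\,\rmd\mu\,\rmd\mu.\]

\begin{prop}
\label{prop:positive}
We have $N_m(E)\geq 0$ for all $m$ and~$E$. If $I$ is an island of period
$q$ in a ring of~$\varphi$, then $N_q(I)>0$.
\end{prop}

\begin{proof}
Let $L$ range over the countably many rings of $f=\varphi^m$ of positive
area. For almost every pair $(x,y)$ outside $\bigcup_L(L\times L)$, either
$x\in\Fix(f)$, or $y\notin L(x)$. In both cases $\ell_m(x,y)>0$, by
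Lemma~\ref{lem:positive} and~\eqref{eqn:outer}. Hence
\begin{equation}
\label{eqn:split}
N_m(E)\geq\sum_LN_m(E\cap L),
\end{equation}
and for $\mu(E)>0$ equality can only hold if almost all of $E$ lies in a
single ring.

The irrational rings contribute non-negatively, by
Proposition~\ref{prop:irrational} and Lemma~\ref{lem:positive}. Let $L$ be
a ring with rotation number $p/q$; by Lemma~\ref{lem:positive} we have
$p\geq 1$. For an island $I\subset L$, the set $E_I:=E\cap I$ is
$f^q$-invariant, and the $q-1$ other islands in the cycle of $I$ meet $E$
in sets of the same area. Proposition~\ref{prop:rational} and
\eqref{eqn:iterate} give
\begin{align*}
mN_m(E\cap L)
&\geq\sum_{I\subset L}\Bigl((q-1)\frac{p}{q}\,\mu(E_I)^2+
  \iint_{E_I\times E_I}\frac{\ell_{mq}-q+1}{q}\,\rmd\mu\,\rmd\mu\Bigr)\\
&=\sum_{I\subset L}\Bigl(\frac{(p-1)(q-1)}{q}\,\mu(E_I)^2+
  mN_{mq}(E_I)\Bigr).
\end{align*}
Thus $N_m(E)\geq\sum_IN_{mq(I)}(E_I)$, where the sum is over the islands of
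all rings, and $q(I)$ is the period of~$I$.

Let $C_0\geq 0$ be the least constant with $N_m(E)\geq-C_0\mu(E)^2$ for all
$m$ and~$E$. It exists because $\ell_m/m\geq-K$. Since
$\mu(E_I)\leq\mu(E)/2$ and $\sum_I\mu(E_I)\leq\mu(E)$, we have just shown
that $C_0/2$ is such a constant, too. So $C_0=0$.

Finally, let $I$ be an island in a ring of $\varphi$ with rotation number
$p/q$, and suppose $N_q(I)=0$. Then equality holds in \eqref{eqn:split} for
$m=q$ and $E=I$, so the closure of $I$ lies in a ring of~$\varphi^q$. This
means that for some $z'\in\Fix(\varphi^q)$ the function $\ell_q(z',\,.\,)$
is a non-integral constant on~$\overline{I}$. By Lemma~\ref{lem:cell}\,(ii)
we must have $z'\in I$. But then this function equals $p+q-1$ on
$\partial I$ by Proposition~\ref{prop:rational}\,(ii), a contradiction.
\end{proof}

\section{Integrable examples}
\label{section:examples}
We now prove Proposition~\ref{prop:examples}. Part (a) is the example of
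\cite{abhs18b} in a different guise, and its integrability is seen as
in~\cite{ghs26}. Parts (b) and (c) come from performing the construction
twice.

Suppose that on an open subset of a Bott-integrable tight $(S^3,\alpha)$
the Reeb flow is a free circle action, with orbits of period $T_0$ and
rotation number~$R_0$. Suppose further that the orbit space is an open
annulus, on which the Bott integral has no critical points. Embed a closed
disc of area $A$ in this annulus; any $A$ smaller than the area of the
annulus is possible. Over the disc we can write
$\alpha=T_0\,\rmd\theta+u\,\rmd\phi$, where $\theta,\phi\in\R/\Z$, and
$u\in[0,A]$ is the area enclosed by a concentric circle.

Given $0<k<T_0/A$ and $A'$ slightly smaller than~$A$, choose a smooth
concave function $H(u)$ with $H'=k$ on $[0,A']$ and $H=0$ near~$A$. A
\emph{twist of strength~$k$} replaces $\alpha$ over the disc by
$(T_0+H)\,\rmd\theta+u\,\rmd\phi$. The new Reeb vector field is
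\[ \frac{\partial_{\theta}-H'\partial_{\phi}}{T_0+H-uH'},
\qquad\text{where}\qquad T_0+H-uH'\geq T_0-AH'>0\]
by concavity. The linear interpolation between the two forms is through
contact forms, so the new form is tight. A closed orbit making $n$ turns in
the $\theta$-direction satisfies
\begin{equation}
\label{eqn:twist}
T(\gamma)\geq n(T_0-AH'),\qquad\rot(\gamma)=n(R_0-H'),
\end{equation}
with $H'\in[0,k]$. The volume changes by $2\int_0^AH\,\rmd u$, which tends
to $-kA^2$ as $A'\rightarrow A$. Choose a Morse function on the annulus
that equals $u$ on the disc and the old integral near the ends. Its lift,
extended by the old integral, is a Bott integral for the new form.

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
We start with the ellipsoid $\pi|z_1|^2/2+\pi|z_2|^2/3=1$ in~$\C^2$, which
has contact volume $6$ and Bott integral $|z_1|^2$. There are two
exceptional orbits, of periods $2$ and~$3$, and every closed orbit has
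$\rot/T=5/6$. The regular orbits have $T_0=6$ and $R_0=5$, and they form an
annulus of area~$1$.

A twist of strength $k<4$ keeps $\Tmin=2$ and $\rot>1$,
by~\eqref{eqn:twist}. The volume can be made arbitrarily close to $6-k$.
Letting $k\rightarrow 4$ proves~(a).

Now take $k=7/2$ instead. On $\{0<u<A'\}$ the new flow is a free circle
action with $T_0\geq 5$ and $R_0=3$, whose orbit space is an annulus of
area~$A'/2$, just below~$1/2$. There we perform a second twist, of strength
$k_2\leq 5$. We still have $\Tmin=2$, and the volume can be made
arbitrarily close to $(10-k_2)/4$. Choosing $k_2$ slightly larger than $2$
proves~(b). For $k_2=5$ the systolic ratio is close to $16/5$, and
\eqref{eqn:twist} shows that $-4/5\leq\rot/T\leq 5/6$ on all closed orbits.
This proves~(c).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{section:proof}
We return to the setting of Section~\ref{section:winding}, now with $m=1$.
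Write $T:=\THopf(\alpha)$. Every point of $\Fix(\varphi)$ lies on a Hopf
orbit \cite[Theorem~1.8]{hryn14}, so
\[ a\geq T\qquad\text{and}\qquad\tau\geq T\ \text{ on }\Fix(\varphi).\]
For a toric contact form, the curve $s\mapsto(s,b(s))$ would be the
boundary of the moment image. The next lemma says that it stays outside the
triangle of the ball of capacity~$T$.

\begin{lem}
\label{lem:triangle}
For every $z\in\Fix(\varphi)$, the corresponding function $b$ satisfies
$s+b(s)\geq T$ on $[0,a]$.
\end{lem}

\begin{proof}
Let $s_0$ be the largest point where $s+b(s)$ is minimal. If $s_0=a$, the
minimum is~$a$. If $s_0=0$, it is $\int r_z\,\rmd\mu$, which equals
$\tau(z)$ by Lemma~\ref{lem:action}. Otherwise $\sigma(s_0)=1$, the layer
$L$ corresponding to $s_0$ has $a_+(L)=s_0<a$ and so lies in $\Int(D)$, and
$\sigma$ is not constant on any interval $[s_0,s_0+\varepsilon]$. Only
countably many layers have positive area. So there are
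$s_n\searrow s_0$ whose layers $L_n$ have area zero and irrational rotation
number. Let $\nu_n$ be an invariant probability measure on~$L_n$. By
Lemma~\ref{lem:action} and \eqref{eqn:outer},
\[ \int\tau\,\rmd\nu_n=\sigma(s_n)s_n+b(s_n).\]
A limit $\nu$ of the $\nu_n$ is carried by $L$ and satisfies
$\int\tau\,\rmd\nu=s_0+b(s_0)$.

Suppose $\nu(U)>0$ for some $U\in\calA(\varphi)$. Then $U$ meets
some~$L_n$, so $z\in\wh{U}$ by Lemma~\ref{lem:cell}\,(ii). Since
$r_z(L)=1$, Lemma~\ref{lem:integer} produces a fixed point in~$U$, which is
absurd. Hence $\nu$ is carried by $\Fix(\varphi)$, and
$\int\tau\,\rmd\nu\geq T$.
\end{proof}

\begin{prop}
\label{prop:volume}
We have $\vol(\alpha)>aT-a^2/2$.
\end{prop}

\begin{proof}
Let $M:=D\setminus\Fix(\varphi)$. If $\mu(M)=0$, then
$\vol(\alpha)\geq aT$, so we assume $\mu(M)>0$. For almost every $x\in M$
we have the ring $L=L(x)$. We write $r>0$ for its rotation number,
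$\delta=a_+-a_-$ for its area, and take $a_{\pm}$ and $b$ relative to the
fixed point $z_{U(x)}$. Put
$\overline{\tau}(x):=\int_D\ell(x,y)\,\rmd\mu(y)$. By \eqref{eqn:outer},
\begin{equation}
\label{eqn:mean}
\overline{\tau}(x)=ra_-+b(a_-)+\int_L\bigl(\ell(x,y)-r\bigr)\,\rmd\mu(y),
\end{equation}
and $ra_-+b(a_-)=ra_++b(a_+)$. We claim that the inequality
\begin{equation}
\label{eqn:key}
\overline{\tau}>T-a_--\frac{\delta}{2}
\end{equation}
holds at almost every point whose ring has area zero, and on average over
each ring of positive area.

If $\delta=0$, the integral in \eqref{eqn:mean} vanishes. If $r$ is
irrational, it vanishes on average by Proposition~\ref{prop:irrational}. In
both cases Lemma~\ref{lem:triangle} gives the lower bound $T-a_-+ra_-$.
This implies \eqref{eqn:key} unless $a_-=\delta=0$, which happens only on a
set of area zero.

Now let $\delta>0$ and $r=p/q$. By Proposition~\ref{prop:rational} and
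\eqref{eqn:iterate},
\[ \iint_{L\times L}(\ell-r)\,\rmd\mu\,\rmd\mu=
\sum_{I\subset L}\Bigl(N_q(I)-\frac{p+q-1}{q}\,\mu(I)^2\Bigr).\]
Each island has area at most $\delta/q$, so
$\sum_I\mu(I)^2\leq\delta^2/q$, and each $N_q(I)$ is positive by
Proposition~\ref{prop:positive}. Whether or not there are islands, the
average of $\overline{\tau}$ over $L$ is therefore strictly larger than
\[ \Theta:=ra_{\pm}+b(a_{\pm})-\frac{p+q-1}{q^2}\,\delta.\]
If $p<q$, we apply Lemma~\ref{lem:triangle} at $a_-$ and find
\[ \Theta\geq T-a_--\frac{2(q-1)}{q^2}\,\delta\geq T-a_--\frac{\delta}{2}.\]
If $p>q$, we apply it at $a_+\geq\delta$ and find
\[ \Theta\geq T+\Bigl(\frac{p}{q}-1-\frac{p+q-1}{q^2}\Bigr)\delta
=T-\Bigl(1-\frac{(p-1)(q-1)}{q^2}\Bigr)\delta\geq T-\frac{\delta}{q}.\]
Since $q\geq 2$, this proves~\eqref{eqn:key}.

It remains to integrate. Consider the following subsets of $D\times D$:
\[ P:=\{(x,y)\co x\in M,\ y\in L(x)^-\},\qquad
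Q:=\{(x,y)\co x\in M,\ y\in L(x)\},\]
and let $P^*$ be the image of $P$ under exchange of the factors. The set
$Q$ is disjoint from~$P$, and it is symmetric up to a null set, so it is
essentially disjoint from~$P^*$. If $(x,y)\in P\cap P^*$, then
$y\in\wh{U}(x)$ and $x\in\wh{U}(y)$ by Lemma~\ref{lem:rings}. This forces
$U(x)=U(y)$ and then $L(y)<L(x)<L(y)$, which is impossible. Hence
\[ \int_M(2a_-+\delta)\,\rmd\mu=(\mu\times\mu)(P\cup P^*\cup Q)\leq a^2.\]
Together with Lemma~\ref{lem:action} and \eqref{eqn:key}, this gives
\[ \vol(\alpha)=\int_{\Fix(\varphi)}\tau\,\rmd\mu+
\int_M\overline{\tau}\,\rmd\mu>aT-\frac{a^2}{2}.\qedhere\]
\end{proof}

Proposition~\ref{prop:volume} applies to every Hopf orbit~$\gamma_0$.
Letting the period $a$ tend to~$T$, we obtain $\vol(\alpha)\geq T^2/2$.
This is Addendum~\ref{add:hopf}, and it implies $\rho(\alpha)\leq 2$.

Suppose that $\rho(\alpha)=2$. Then $T=\Tmin(\alpha)$. A sequence of Hopf
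orbits with periods tending to $T$ has a subsequence converging in $C^1$ to
a closed orbit of period $\Tmin(\alpha)$. This orbit is simple, so it is
transversely isotopic to the nearby Hopf orbits and hence is itself a Hopf
orbit. Proposition~\ref{prop:volume} with $a=T$ now gives
$\vol(\alpha)>T^2/2$, a contradiction. Thus $\rho(\alpha)<2$.

Finally, Bott-integrable Reeb flows have zero topological entropy by a
theorem of Paternain~\cite{pate91}; see \cite[Section~1.2]{ghs24}. The
statement about the supremum follows from
Proposition~\ref{prop:examples}\,(a). This completes the proof of
Theorem~\ref{thm:main}.

\end{document}
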